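\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\R{{\bf R}}

\begin{document}
\title{Finite time blow up in the energy space \\
and strong instability of solitons \\
for gKdV equations with exponential nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a criterion for finite time blow up in $H^1$ for the generalized KdV
equations $u_t+(u_{xx}+f(u))_x=0$, where $f$ is convex and grows
exponentially. An example is $u_t+u_{xxx}+e^uu_x=0$. Below the action of a
large soliton, and under a mild bound on the mass, a solution blows up if and
only if it is initially higher than that soliton. Hence large solitons are
unstable by blow up, and all data with sufficiently negative energy blow up.
The proof uses a cubic virial functional, bounded in terms of the $L^2$ norm,
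and a nonlinear deformation which replaces scaling. For even powers $u^p$ the
method does not reach blow up. It shows that arbitrarily small perturbations of
the soliton can grow by a factor of order $p^2$.
\end{abstract}

\section{Introduction}

This paper is about the formation of singularities for the generalized
Korteweg--de Vries equations
\begin{equation}\label{kdv}
\left\{\begin{array}{l}
u_t+(u_{xx}+f(u))_x=0,\quad x\in\R,\\[4pt]
u(0,x)=u_0(x),\quad u_0\in H^1(\R).
\end{array}\right.
\end{equation}
We always assume
\begin{itemize}
\item[(H1)] $f\in C^\infty(\R)$ is convex, $f(0)=f'(0)=0$, and $f(s)>0$ for $s>0$.
\end{itemize}
This includes the even powers. The main results also require fast growth at
$+\infty$:
\begin{itemize}
\item[(H2)] $sf'(s)/f(s)\to+\infty$ as $s\to+\infty$, and there is
$\theta\in(0,1)$ such that $f(\theta s)^2\le f(s)$ for all large $s$.
\end{itemize}
The model case is $f(s)=e^s-1-s$. In a moving frame it is the equation
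$u_t+u_{xxx}+e^uu_x=0$, which is also the formal limit of the power equations
as $p\to+\infty$, since $(1+s/p)^p\to e^s$. Other examples are $\cosh s-1$ and
$s^p\exp\big((1+s^2)^{\gamma/2}\big)$, with $p\ge2$ even and $\gamma>0$ as small
as one wishes.

\medskip

We use the following facts from the local theory. They are obtained by the
method of Kenig, Ponce and Vega \cite{KPV}; see \cite{MM08} for general $f$, and
Kato \cite{K} for smoother data. Each $u_0\in H^1(\R)$ generates a maximal
solution $u\in C((T_-,T_+),H^1(\R))$. If $T_\pm$ is finite, then
$|u(t)|_{H^1}\to+\infty$ as $t\to T_\pm$. With $F(s)=\int_0^sf$, the mass and
the energy
\begin{equation}\label{cons}
M(u)=\int u^2,\qquad E(u)=\frac12\int u_x^2-\int F(u)
\end{equation}
do not depend on time. The same is then true of the action
$S_c=E+\frac c2M$, for any $c>0$.

Under (H2), or for an even power, the function $2F(s)/s^2$ increases from $0$ to
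$+\infty$ on $(0,+\infty)$. So for each $c>0$ there is a unique $A_c>0$ with
$2F(A_c)=cA_c^2$. It is the height of the soliton $Q_c(x-ct)$, where $Q_c$ is
the positive even solution in $H^1$ of
$$Q_c''+f(Q_c)=cQ_c,\qquad (Q_c')^2=cQ_c^2-2F(Q_c),\qquad \max Q_c=A_c.$$

{\sl We call $Q_c$ strongly unstable if every neighborhood of $Q_c$ in $H^1$
contains data for which $T_+<+\infty$.}

\medskip

Here is a summary of earlier work, most of which deals with $f(u)=u^p$.

\smallskip

- In the subcritical case $p<5$, all solutions are global. Martel, Merle and
Tsai \cite{MMT} proved that decoupled sums of $N$ solitons are stable and
asymptotically stable. Their argument combines the energy with the local
conservation law for $u^2$, tested against monotone weights. Asymptotic
stability for general $f$ is studied in \cite{MM08}.

\smallskip

- In the critical case $p=5$, negative energy solutions close to the soliton
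blow up, by work of Merle \cite{M} and Martel and Merle \cite{MM02}. The flow
near the soliton was described by Martel, Merle and Rapha\"el \cite{MMR1}. Many
blow up rates occur, as does blow up in infinite time \cite{MMR3,MP}.

\smallskip

- In the supercritical case $p>5$, the solitons are unstable (Bona, Souganidis
and Strauss \cite{BSS}), and solutions below the soliton threshold are global
(Farah, Linares and Pastor \cite{FLP}). The introduction of \cite{MMT} records
two expectations: solutions can blow up, and this happens arbitrarily near the
solitons. Both are supported by computations \cite{BDKM,DK,KP}. For $p$ slightly
larger than $5$, Koch \cite{Ko} constructed self-similar profiles, and Lan
\cite{L} obtained an open set of blow up data. For recent results on general
supercritical solutions, see \cite{FM}.

\smallskip

The blow up results just cited rest on a perturbative analysis near the critical
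soliton. For nonlinear Schr\"odinger equations there is a different route.
Glassey's virial argument \cite{G} gives blow up from an inequality on the data,
and Berestycki and Cazenave \cite{BC} deduced from it the strong instability of
ground states. We know of no such criterion in the literature for any
supercritical equation of the form (\ref{kdv}).

\bigskip

We prove one here for the nonlinearities (H2). It needs no decay, symmetry or
sign of the data.

\begin{theorem}[Global existence or blow up below a soliton]\label{MAIN}
Assume (H1) and (H2). There exists $c_0>0$ with the following property. Let
$c\ge c_0$, and let $u_0\in H^1(\R)$ satisfy
\begin{equation}\label{hyp}
S_c(u_0)<S_c(Q_c),\qquad M(u_0)\le f(A_c/2)^{1/8}.
\end{equation}
Then $\sup u_0\ne A_c$, and the following alternative holds.

(i) If $\sup u_0<A_c$, the solution is global and bounded in $H^1$.

(ii) If $\sup u_0>A_c$, then $T_-$ and $T_+$ are finite. Both $|u_x(t)|_{L^2}$
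and $\sup u(t)$ tend to $+\infty$ as $t\to T_\pm$.
\end{theorem}

As $c\to+\infty$, the bound on the mass in (\ref{hyp}) tends to $+\infty$,
whereas $M(Q_c)\to0$. So for large $c$ the theorem covers all data with
$M(u_0)=M(Q_c)$ and $E(u_0)<E(Q_c)$.

\begin{corollary}[Strong instability and open sets of blow up data]\label{COR}
Assume (H1) and (H2). In each of the following cases the solution blows up in
finite time, in both directions.

(i) $u_0=\lambda Q_c$, where $1<\lambda\le2$ and $c\ge c_1$, for some
$c_1=c_1(f)$. In particular, $Q_c$ is strongly unstable for all $c\ge c_1$.

(ii) $M(u_0)\le M_0$ and $E(u_0)<-C(M_0)$, where $M_0>0$ is arbitrary and
$C(M_0)$ depends only on $f$ and $M_0$.

(iii) $u_0=\lambda\phi$, where $\phi\in H^1(\R)$, $\phi\ge0$, $\phi\not\equiv0$,
and $\lambda$ is large enough.
\end{corollary}

The same functional gives an estimate for every solution.

\begin{theorem}[Averaged $H^1$ bound]\label{AVER}
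Assume (H1) and (H2). For any $u_0\in H^1(\R)$ and any bounded interval
$I\subset(T_-,T_+)$,
$$\int_I\int\big(u_x^2+|u|f(u)\big)\,dx\,dt\le C\,(1+|I|),$$
where $C$ depends only on $f$, $M(u_0)$ and $E(u_0)$. In particular, no global
solution satisfies $|u(t)|_{H^1}\to+\infty$ as $t\to+\infty$.
\end{theorem}

For pure powers we prove less.

\begin{theorem}[Growth for even powers]\label{POW}
Let $f(s)=s^p$ with $p\ge6$ even. If $S_1(u_0)<S_1(Q_1)$ and $\sup u_0>A_1$, then
$$\limsup_{t\to T_+}\ \sup_x u(t,x)\ \ge\ \frac{p^2}{64}\,\big(p\,M(u_0)\big)^{-2/p}.$$
\end{theorem}

This applies to $u_0=\lambda Q_1$ for every $\lambda>1$. For large $p$ and
$\lambda$ near $1$, the initial height is about $1$ and the lower bound is about
$p^2/64$.

\medskip

{\bf Remark 1.}\quad {\sl We do not prove Theorem \ref{MAIN} (ii) for pure
powers.} The inequality on which our proof rests is false for them at large
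heights; see the end of \S4.

\medskip

{\bf Remark 2.}\quad The constant $C(M_0)$ in Corollary \ref{COR} cannot be
replaced by $0$ in general. For $f(s)=e^s-1-s$, small solitons are close to those
of the KdV equation, and they have negative energy.

\medskip

{\bf Remark 3.}\quad The use of invariant regions goes back to Payne and
Sattinger \cite{PS}, and part (i) of Theorem \ref{MAIN} is a standard fact of
this kind. The scheme of \S3 is modeled on \cite{BC}. Pairing two conservation
laws in one space dimension is a known device; see Planchon and Vega \cite{PV}.
Tao \cite{T} compared the transport of mass and energy for the defocusing gKdV
equation, and Mu\~noz and Ponce \cite{MuP} used the sign of the flux $f(u)$ to
prove local decay. The contribution of this paper is the use of the functional
and of the deformation described next.

\medskip

We now explain the proof. We test the conservation law for $u^2$ against a weight
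built from the solution, namely a primitive $U$ of $u$. Formally,
\begin{equation}\label{formal}
\frac d{dt}\int u^2\,U=\Phi(u):=\int g(u)-3\int u\,u_x^2,
\qquad g(s)=s^2f(s)-2sF(s).
\end{equation}
After removing the very low frequencies of $U$, the quantity $\int u^2U$ is
bounded in terms of the mass alone, and (\ref{formal}) holds up to a small error
(\S2). So a solution on which $\Phi$ stays above a positive constant cannot
exist for all time.

To find the sign of $\Phi$, we use the deformation
$$u\ \longmapsto\ \frac u{1+\tau u},\qquad dx\ \longmapsto\ (1+\tau u)^2dx .$$
It preserves the mass and lowers the height, and the derivative of the energy
along it is exactly $\Phi$. When the height reaches $A_c$, the action is at least
$S_c(Q_c)$. A concavity property along the deformation then gives
$\Phi(u)\ge A_c\,(S_c(Q_c)-S_c(u))$ (\S3). For this property, the integral
$\int g(u)$ must come mostly from points where $u$ is comparable to its maximum.
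This is what (H2) ensures. Theorems \ref{AVER} and \ref{POW} are proved in \S4,
and elementary facts about $f$ are proved in the Appendix.

\section{Invariant regions and a bounded virial functional}

Set $h(s)=s^2g'(s)-2sg(s)$. By Lemma \ref{ELEM} (see Appendix), (H1) implies, for
all $s\in\R$,
\begin{equation}\label{elem}
sF(s)\ge0,\qquad 0\le g(s)\le s^2f(s),\qquad
2|F(s)|\le|s|f(s)\le g(s)+C_1s^2 .
\end{equation}
Moreover, $g$ and $h$ are positive on $(0,+\infty)$. For $u\in H^1(\R)$ we write
$u_+=\max(u,0)$ and
$${\cal N}(u)=\int\big(g(u)+|u|f(u)+u_x^2\big).$$
For $v\in H^1(\R)$ with $v\ge0$ we write
$$G(v)=\int g(v),\qquad K(v)=3\int v\,v_x^2,\qquad\hbox{so that}\quad
\Phi(v)=G(v)-K(v).$$
Negative values of $u$ always contribute with a favorable sign. Indeed, by
(\ref{elem}),
\begin{equation}\label{neg}
E(u_+)\le E(u),\qquad S_c(u_+)\le S_c(u),\qquad
\Phi(u)\ge\Phi(u_+)+\int_{u<0}g(u).
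\end{equation}

\subsection{Invariant regions}

\begin{lemma}[Barrier at the height of the soliton]\label{BARRIER}
Let $c>0$.

(i) If $v\in H^1(\R)$ and $\sup v=A_c$, then $S_c(v)\ge S_c(Q_c)$.

(ii) Let $S_c(u_0)<S_c(Q_c)$. Then $\sup u(t)-A_c$ never vanishes and has a
constant sign. If this sign is negative, $u$ is global and bounded in $H^1$.
\end{lemma}

{\bf Proof.}\quad For $s\le A_c$ we have $cs^2-2F(s)\ge0$. Denote its square root
by $W(s)$. If $\sup v=A_c$, then $v$ goes from $0$ to $A_c$ and back, and so
$$S_c(v)=\frac12\int\big(v_x^2+W(v)^2\big)\ge\int W(v)|v_x|\ge2\int_0^{A_c}W .$$
Both inequalities are equalities for $v=Q_c$. This proves (i).

The first claim in (ii) follows from (i), the conservation of $S_c$ and the
continuity of $t\mapsto\sup u(t)$. If $\sup u(t)<A_c$, then
$\frac12\int u_x^2(t)\le S_c(u_0)$, which gives the second claim.

\medskip

Since $F\le0$ on $(-\infty,0]$ and $F(s)/s^2$ increases on $(0,+\infty)$, we also
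have, for any $B>0$,
\begin{equation}\label{height}
\sup u\le B\quad\Longrightarrow\quad
\int u_x^2\le2E(u)+2\,\frac{F(B)}{B^2}\,M(u).
\end{equation}

\subsection{The virial inequality}

\begin{lemma}[Bounded virial functional]\label{VIRIAL}
Assume (H1). Let $u$ be a solution of (\ref{kdv}) of mass $M>0$, and let
$\delta>0$. There is a $C^1$ function ${\cal J}$ on $(T_-,T_+)$ such that
\begin{equation}\label{virial}
|{\cal J}(t)|\le\frac{3M^2}{4\delta},\qquad
{\cal J}'(t)\ge\Phi(u(t))-\delta\,{\cal N}(u(t)).
\end{equation}
\end{lemma}

{\bf Proof.}\quad Let $L=9M/(4\delta^2)$, and define
$$k(x)=\frac12\,{\rm sgn}(x)\,e^{-|x|/L},\qquad\chi(x)=\frac1{2L}e^{-|x|/L},\qquad
{\cal J}(t)=\int u^2\,(k*u).$$
We have $|k|_{L^2}=\sqrt L/2$ and $|\chi|_{L^2}=1/(2\sqrt L)$. Therefore
\begin{equation}\label{kernel}
|k*u|_{L^\infty}\le\frac{3M}{4\delta},\qquad|\chi*u|_{L^\infty}\le\frac\delta3 ,
\end{equation}
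and the bound on ${\cal J}$ follows. Note also that $(k*w)_x=Pw$, where
$Pw=w-\chi*w$. The operator $P$ is symmetric and commutes with $\partial_x$.

Let $w$ and $\varphi$ be the convolutions in $x$ of $u$ and $f(u)$ with the same
mollifier. Then $w_t+(w_{xx}+\varphi)_x=0$, and so
$$(w^2)_t=-\big((w^2)_{xx}-3w_x^2\big)_x-2w\varphi_x,\qquad
(k*w)_t=-P(w_{xx}+\varphi).$$
In the derivative of $\int w^2(k*w)$, the terms $\int(w^2)_{xx}Pw$ and
$-\int w^2Pw_{xx}$ cancel. We are left with
$$\frac d{dt}\int w^2(k*w)=-3\int w_x^2\,Pw-2\int w\varphi_x\,(k*w)
-\int\varphi\,P(w^2).$$
The right hand side is a continuous function of $(w,\varphi)\in H^1\times H^1$.
Since $u$ and $f(u)$ are continuous in time with values in $H^1$, we may remove
the mollifier. Using $u\,(f(u))_x=(uf(u)-F(u))_x$, we obtain
\begin{eqnarray*}
{\cal J}'&=&\int\big(2uf(u)-2F(u)-3u_x^2\big)\,Pu-\int f(u)\,P(u^2)\\
&=&\Phi(u)-\int\big(2uf(u)-2F(u)-3u_x^2\big)(\chi*u)+\int f(u)\,(\chi*u^2).
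\end{eqnarray*}
The last term is nonnegative, because $f\ge0$. By (\ref{elem}) we have
$|sf(s)-F(s)|\le|s|f(s)$. So by (\ref{kernel}), the middle term is at most
$\delta{\cal N}(u)$ in absolute value. This proves the lemma.

\subsection{Coercivity of $\Phi$}

Let $v\in H^1(\R)$, $v\ge0$, with $\max v=A$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\sqrt{G(v)K(v)}\ \ge\ \sqrt3\int\sqrt{v\,g(v)}\;|v_x|\ \ge\
2\sqrt3\int_0^A\sqrt{s\,g(s)}\,ds .
\end{equation}

In the rest of this subsection we assume (H2). Set
$$\vartheta=\theta^3/2,\qquad X=X(A)=f(A/2)^{1/8}.$$
There is $\overline A$, depending only on $f$, such that for $A\ge\overline A$,
\begin{equation}\label{large}
\vartheta A\ge1,\qquad X\ge A\ge2,\qquad f(\vartheta A)\le X,\qquad
\sqrt{G(v)K(v)}\ge X^4 .
\end{equation}
Indeed, $f$ grows faster than any power by Lemma \ref{ELEM}, which gives
$X\ge A$. The third inequality is (H2) applied three times. For the last one,
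restrict the final integral in (\ref{CS}) to $[A/2,A]$. There
$sg(s)\ge f(s)\ge f(A/2)$, since $g(s)\sim s^2f(s)$.

\begin{lemma}[Coercivity]\label{COERC}
Assume (H1) and (H2), and let $M_0,E_0>0$. There exists $C_0>0$ such that every
$u\in H^1(\R)$ with $M(u)\le M_0$ and $E(u)\le E_0$ satisfies
$${\cal N}(u)\le6\,\Phi(u)+C_0 .$$
\end{lemma}

{\bf Proof.}\quad Let $v=u_+$, $A=\max v$, $G=G(v)$ and $K=K(v)$. By (\ref{neg}),
\begin{equation}\label{Kup}
K\le3A\int v_x^2\le6A\Big(E_0+\int F(v)\Big).
\end{equation}
Suppose that $A\ge\overline A$. We split the last integral at the level
$\vartheta A$. Since $F(s)/s^2$ is increasing, (\ref{elem}) and (\ref{large})
give
$$\int_{v\le\vartheta A}F(v)\le M_0\,\frac{F(\vartheta A)}{(\vartheta A)^2}\le M_0X .$$
On the other hand,
$$A\int_{v>\vartheta A}F(v)\le\omega(A)\,G,\qquad\hbox{where}\quad
\omega(A)=\frac1\vartheta\,\sup_{s>\vartheta A}\frac{sF(s)}{g(s)},$$
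and $\omega(A)\to0$ as $A\to+\infty$ by Lemma \ref{ELEM}. Using $A\le X$ and
$X^4\le G+K$, we deduce from (\ref{Kup}) that
$$K\le6(E_0+M_0)X^2+6\omega(A)G\le6\Big(\frac{E_0+M_0}{X^2}+\omega(A)\Big)(G+K).$$
Hence there is $A_0=A_0(f,M_0,E_0)\ge\overline A$ such that $K\le G/2$ when
$A\ge A_0$. When $A\le A_0$, (\ref{Kup}) bounds $K$ by a constant. In both cases
$K\le G/2+C$, and (\ref{neg}) gives
$$\int g(u)\le2\Phi(u)+C .$$
Finally, by (\ref{elem}), we have $\int|u|f(u)\le\int g(u)+C_1M_0$ and
$\int u_x^2\le2E_0+\int|u|f(u)$. Thus ${\cal N}(u)\le3\int g(u)+C$, and the lemma
follows.

\section{Proof of the blow up result}

The main step is a lower bound for $\Phi$ above the soliton. We state it under a
condition which will also be used for powers.

\medskip

{\sl Let $M>0$, and let $\Gamma\subset(0,+\infty)$ be an interval. We say that
condition ${\cal S}(M,\Gamma)$ holds if every $v\in H^1(\R)$ with $v\ge0$,
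$M(v)\le M$, $\max v\in\Gamma$ and $K(v)\le G(v)$ satisfies}
\begin{equation}\label{steep}
\int h(v)\ \ge\ 8\,(\max v)\,G(v).
\end{equation}

\begin{proposition}[Variational estimate]\label{VAR}
Assume (H1), and let $c>0$ be such that $A_c$ is defined. Let $u\in H^1(\R)$
satisfy $S_c(u)<S_c(Q_c)$ and $A=\sup u>A_c$. If ${\cal S}(M(u),[A_c,A])$ holds,
then
$$\Phi(u)\ \ge\ A_c\,\big(S_c(Q_c)-S_c(u)\big).$$
\end{proposition}

{\bf Proof.}\quad By (\ref{neg}), it is enough to prove the inequality for
$v=u_+$.

\medskip

{\sl Step 1.} The deformation.\quad For $\tau\ge0$, the map
$y_\tau(x)=\int_0^x(1+\tau v)^2$ is a bi-Lipschitz $C^1$ diffeomorphism of $\R$.
Define $v_\tau\in H^1(\R)$ by
$$v_\tau(y_\tau(x))=\frac{v(x)}{1+\tau v(x)} .$$
Then $v_\tau\ge0$, $v_0=v$, and $A(\tau):=\max v_\tau=A/(1+\tau A)$. Moreover,
$(\partial_yv_\tau)(y_\tau(x))=v_x(1+\tau v)^{-4}$. Let $\varphi$ be a smooth
function with $\varphi(0)=\varphi'(0)=0$, and let $j\ge0$ be an integer. Changing
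variables gives
$$\int\varphi(v_\tau)\,dy=\int\varphi\Big(\frac v{1+\tau v}\Big)(1+\tau v)^2dx,
\qquad
\int v_\tau^j(\partial_yv_\tau)^2dy=\int\frac{v^jv_x^2}{(1+\tau v)^{6+j}}\,dx .$$
As $v$ is bounded and belongs to $H^1$, we can differentiate under the integral
sign:
\begin{eqnarray*}
\frac d{d\tau}\int\varphi(v_\tau)&=&\int\big(2v_\tau\varphi(v_\tau)-v_\tau^2\varphi'(v_\tau)\big),\\
\frac d{d\tau}\int v_\tau^j(\partial_yv_\tau)^2&=&-(6+j)\int v_\tau^{j+1}(\partial_yv_\tau)^2 .
\end{eqnarray*}
Write $G(\tau)=G(v_\tau)$ and $K(\tau)=K(v_\tau)$. Both are positive. We take in
turn $\varphi(s)=s^2$, $F(s)$, $g(s)$, and $j=0,1$. We find that $M(v_\tau)$ is
constant and that
\begin{equation}\label{flow}
\frac d{d\tau}S_c(v_\tau)=G-K,\qquad G'=-\int h(v_\tau)<0,\qquad
K'=-21\int v_\tau^2(\partial_yv_\tau)^2\ge-7A(\tau)K .
\end{equation}

\medskip

{\sl Step 2.} Concavity.\quad Let $\tau_*=1/A_c-1/A$, so that $A(\tau_*)=A_c$.
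Let $\Theta=K/G$. At any $\tau\in[0,\tau_*]$ where $\Theta(\tau)\le1$, inequality
(\ref{steep}) applies to $v_\tau$. Hence, by (\ref{flow}),
\begin{equation}\label{Theta}
\frac{\Theta'}\Theta\ \ge\ \frac1G\int h(v_\tau)-7A(\tau)\ \ge\ A(\tau)>0 .
\end{equation}
It follows that once $\Theta\ge1$, this remains true up to $\tau_*$. So the set
$\{\Theta<1\}$ is an initial subinterval of $[0,\tau_*]$, possibly empty. On it,
$G$ and $1-\Theta$ are positive and decreasing, and therefore so is
$G-K=G(1-\Theta)$. Outside it, $G-K\le0$. Thus
$$G(\tau)-K(\tau)\le\max(\Phi(v),0)\qquad\hbox{for all }\tau\in[0,\tau_*].$$

\medskip

{\sl Step 3.} Conclusion.\quad We apply Lemma \ref{BARRIER} (i) to $v_{\tau_*}$.
With (\ref{flow}) and Step 2, this gives
$$0<S_c(Q_c)-S_c(v)\le S_c(v_{\tau_*})-S_c(v)\le\tau_*\max(\Phi(v),0).$$
Hence $\Phi(v)>0$. Since $\tau_*<1/A_c$, the proposition is proved.

\begin{lemma}[The condition holds at large heights]\label{STEEP}
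Assume (H1) and (H2). There exists $c_0>0$ such that
${\cal S}(X(A_c),[A_c,+\infty))$ holds for all $c\ge c_0$.
\end{lemma}

{\bf Proof.}\quad By Lemma \ref{ELEM}, $h(s)/(sg(s))\to+\infty$. Since
$A_c\to+\infty$ with $c$, we may choose $c_0$ such that $A_{c_0}\ge\overline A$
and
$$h(s)\ge\frac{16}\vartheta\,s\,g(s)\qquad\hbox{for }s\ge\vartheta A_{c_0}.$$
Let $c\ge c_0$. Let $v\ge0$ satisfy $A=\max v\ge A_c$, $M(v)\le X(A_c)$ and
$K(v)\le G(v)$. Write $X=X(A)$, so that $M(v)\le X$. By (\ref{large}) we have
$G(v)\ge X^4$. Then, by (\ref{elem}),
$$\int_{v\le\vartheta A}g(v)\le f(\vartheta A)\,M(v)\le X^2\le\frac12\,G(v).$$
As $h\ge0$ on $[0,+\infty)$, we conclude that
$$\int h(v)\ge16A\int_{v>\vartheta A}g(v)\ge8A\,G(v).$$

\bigskip

{\bf Proof of Theorem \ref{MAIN}.}\quad Let $c_0$ be given by Lemma \ref{STEEP}.
In view of Lemma \ref{BARRIER}, only (ii) remains to be proved. Assume
(\ref{hyp}) and $\sup u_0>A_c$, and set
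$$M=M(u_0),\qquad\eta=A_c\,\big(S_c(Q_c)-S_c(u_0)\big)>0 .$$
By Lemma \ref{BARRIER}, $\sup u(t)>A_c$ on $(T_-,T_+)$. By the conservation laws,
Lemma \ref{STEEP} and Proposition \ref{VAR},
$$\Phi(u(t))\ge\eta\qquad\hbox{for all }t\in(T_-,T_+).$$
By Lemma \ref{COERC}, ${\cal N}(u(t))\le6\Phi(u(t))+C_0$, with $C_0$ independent
of $t$. We apply Lemma \ref{VIRIAL} with
$\delta=\min\big(\frac1{12},\frac\eta{4C_0}\big)$ and obtain
$${\cal J}'(t)\ge(1-6\delta)\,\Phi(u(t))-C_0\delta\ge\frac\eta4 .$$
Since $|{\cal J}|\le3M^2/(4\delta)$, this forces
$$T_+-T_-\le\frac{6M^2}{\delta\,\eta}<+\infty .$$
By the local theory and the conservation of mass, $|u_x(t)|_{L^2}\to+\infty$ as
$t\to T_\pm$. By (\ref{height}), $\sup u(t)\to+\infty$ as well. This proves
Theorem \ref{MAIN}.

\bigskip

{\bf Proof of Corollary \ref{COR}.}

(i) By Lemma \ref{ELEM}, $M(Q_c)\to0$. So there is $c_1\ge c_0$ such that
$4M(Q_c)\le X(A_c)$ for $c\ge c_1$. The equation of $Q_c$ gives
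$\int\big((Q_c')^2+cQ_c^2\big)=\int Q_cf(Q_c)$. Hence, for $\lambda>1$,
$$\frac d{d\lambda}S_c(\lambda Q_c)=\int Q_c\big(\lambda f(Q_c)-f(\lambda Q_c)\big)<0,$$
because $f(s)/s$ is increasing. Thus Theorem \ref{MAIN} (ii) applies to
$\lambda Q_c$ for $1<\lambda\le2$.

\smallskip

(ii) Fix $c\ge c_0$ with $X(A_c)\ge M_0$, and set $C(M_0)=cM_0/2$. Then
$S_c(u_0)<0<S_c(Q_c)$. Since $S_c(v)\ge0$ whenever $\sup v\le A_c$, we have
$\sup u_0>A_c$. So Theorem \ref{MAIN} (ii) applies.

\smallskip

(iii) Let $m=\max\phi$, and choose $c=c(\lambda)$ such that $A_c=m\lambda/4$.
Then $\sup u_0>A_c$. For large $\lambda$ we have $c\ge c_0$ and
$M(u_0)\le X(A_c)$, since $f$ grows faster than any power. Let $\mu>0$ be the
measure of the set $\{\phi>m/2\}$. As $cA_c^2=2F(A_c)$,
$$S_c(\lambda\phi)\le C_\phi\big(A_c^2+F(A_c)\big)-\mu\,F(2A_c).$$
By Lemma \ref{ELEM}, $sF'(s)/F(s)\to+\infty$. Hence $F(2s)/F(s)$ and $F(s)/s^2$
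tend to $+\infty$, and the right hand side is negative for large $\lambda$. Again
Theorem \ref{MAIN} (ii) applies.

\section{Proof of the averaged bound and of the growth result}

\subsection{Averaged bound for all solutions}

{\bf Proof of Theorem \ref{AVER}.}\quad We may assume that $M=M(u_0)>0$. We use
Lemma \ref{VIRIAL} with $\delta=1/12$, together with Lemma \ref{COERC}. This gives
$|{\cal J}|\le9M^2$ and
$${\cal J}'\ge\frac1{12}\,{\cal N}(u)-\frac{C_0}6 .$$
Integrating over $I$, we obtain
$$\int_I{\cal N}(u(t))\,dt\le216\,M^2+2C_0\,|I| .$$
Both claims of the theorem follow.

\subsection{Even powers}

{\bf Proof of Theorem \ref{POW}.}\quad Set
$$M=M(u_0),\qquad B=\frac{p^2}{64}(pM)^{-2/p},\qquad\kappa=\frac{p-1}{p+1}.$$
Here $g(s)=\kappa s^{p+2}$, $h(s)=p\,s\,g(s)$, and
$A_1=(\frac{p+1}2)^{1/(p-1)}>1$. By Lemma \ref{BARRIER}, $\sup u(t)>A_1$ for all
$t$. So we may assume that $B>A_1$.

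\medskip

{\sl Step 1.} Condition ${\cal S}(M,[A_1,B])$ holds.\quad Let $v\ge0$ satisfy
$M(v)\le M$, $A=\max v\in[A_1,B]$ and $K(v)\le G(v)$. By (\ref{CS}),
$$\int v^{p+2}\ge\frac{4\sqrt3}{\sqrt\kappa\,(p+5)}\,A^{\frac{p+5}2}
\ge\frac1p\,A^{p/2}.$$
H\"older's inequality gives
$\int v^{p+2}\le\big(\int v^{p+3}\big)^{\frac p{p+1}}M^{\frac1{p+1}}$. Therefore
$$\frac1{G(v)}\int h(v)=p\,\frac{\int v^{p+3}}{\int v^{p+2}}
\ge p\Big(\frac1M\int v^{p+2}\Big)^{1/p}\ge p\,(pM)^{-1/p}\sqrt A
=8\sqrt{AB}\ge8A .$$

\medskip

{\sl Step 2.} Conclusion.\quad Suppose that the theorem fails. Then
$\sup u(t)\le B$ on some interval $[t_0,T_+)$. By (\ref{height}), $u$ is bounded
in $H^1$ on this interval. Hence $T_+=+\infty$, and ${\cal N}(u(t))\le C$ for
$t\ge t_0$. By Step 1 and Proposition \ref{VAR}, for $t\ge t_0$,
$$\Phi(u(t))\ge\eta:=A_1\big(S_1(Q_1)-S_1(u_0)\big)>0 .$$
Lemma \ref{VIRIAL} with $\delta=\eta/(2C)$ now gives a bounded function whose
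derivative is at least $\eta/2$ on $[t_0,+\infty)$. This contradiction proves the
theorem.

\bigskip

For powers, the restriction on the height cannot be dropped from Proposition
\ref{VAR}. To see this, fix $\phi\ge0$ with compact support, $E(\phi)>0$ and
$\Phi(\phi)<0$; a small multiple of any smooth bump will do. Add to it a plateau
with disjoint support, of height $b$ and length $2(p+1)E(\phi)\,b^{-p-1}$, with
affine sides of length $1$. As $b\to0$, the energy of the sum tends to
$-E(\phi)$, while $\Phi$ tends to $\Phi(\phi)$. So there are functions with $E<0$
and $\Phi<0$. Since $p>5$, scaling produces such functions with arbitrarily small
mass and $S_1<0$. A blow up criterion for pure powers therefore needs a further
idea.

\section*{Appendix: Properties of the nonlinearity and of large solitons}

\begin{lemma}[Elementary properties]\label{ELEM}
(i) Assume (H1). Then (\ref{elem}) holds. On $(0,+\infty)$, the functions $g$ and
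$h$ are positive, and $f(s)/s$ and $F(s)/s^2$ are strictly increasing.

(ii) Assume also (H2). Then $f$ and $F$ grow faster than any power at $+\infty$,
and as $s\to+\infty$,
$$\frac{sf(s)}{F(s)}\to+\infty,\qquad\frac{g(s)}{s^2f(s)}\to1,\qquad
\frac{sF(s)}{g(s)}\to0,\qquad\frac{h(s)}{s\,g(s)}\to+\infty .$$
Moreover, $M(Q_c)\to0$ as $c\to+\infty$.
\end{lemma}

{\bf Proof.}\quad (i) Let $\pm$ be the sign of $s$. Taylor's formula gives
$$f(s)=\int_0^{|s|}(|s|-r)f''(\pm r)\,dr,\qquad
F(s)=\pm\frac12\int_0^{|s|}(|s|-r)^2f''(\pm r)\,dr,$$
and hence
$$g(s)=|s|\int_0^{|s|}r\,(|s|-r)\,f''(\pm r)\,dr .$$
Since $f''\ge0$, this gives all the inequalities in (\ref{elem}) except the last.
For the last one, split the integral defining $|s|f(s)$ at $r=1$. The part where
$r\ge1$ is at most $g(s)$. The rest is at most $C_1s^2$, with
$C_1=\max(f'(1),-f'(-1))$.

Let $s>0$. Then $f''$ does not vanish identically on $(0,s)$, because $f(s)>0$.
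Thus $g(s)>0$, and
$$h(s)=s^2\int_0^sr^2f''(r)\,dr>0,\qquad
\Big(\frac fs\Big)'=\frac1{s^2}\int_0^srf''(r)\,dr>0,\qquad
\Big(\frac F{s^2}\Big)'=\frac g{s^4}>0 .$$

(ii) The growth of $f$, and hence of $F$, follows from $sf'/f\to+\infty$. Since
$(sf)'/F'=1+sf'/f$, l'H\^opital's rule gives $sf/F\to+\infty$. The next two limits
then follow from the definition of $g$. As $g'=s^2f'-2F$,
$$\frac h{sg}=\frac{sg'}g-2=(1+o(1))\,\frac{sf'}f+O(1)\to+\infty .$$

Finally, let $q(s)=2F(s)/s^2$, so that $q(A_c)=c$. Since $sq'/q=sf/F-2$, the
function $q(s)/s$ is increasing for large $s$. So for large $c$ we have
$q(s)\le cs/A_c$ on $[A_c/2,A_c]$, and $q\le c/2$ on $(0,A_c/2]$. Using
$(Q_c')^2=Q_c^2\,(c-q(Q_c))$, we obtain
$$M(Q_c)=2\int_0^{A_c}\frac{s\,ds}{\sqrt{c-q(s)}}\le C\,\frac{A_c^2}{\sqrt c}
=C\,\frac{A_c^3}{\sqrt{2F(A_c)}} ,$$
which tends to $0$ as $c\to+\infty$.

\end{document}
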